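\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,mathrsfs,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}
\newcommand{\X}{{\rm X}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\A}{\mathscr A}
\newcommand{\DD}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\sfL}{{\sf L}}
\newcommand{\D}{{\rm D}}
\newcommand{\rH}{{\rm H}}
\newcommand{\rW}{{\rm W}}
\newcommand{\BV}{{\rm BV}}
\newcommand{\Der}{{\rm Der}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{{:}#1{:}}
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\div}{{\rm div}}
\newcommand{\fr}{\penalty-20\null\hfill\(\blacksquare\)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
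\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Markov uniqueness and cylinder algebras for Euclidean fields]{Markov uniqueness and cylinder algebras \\ for Euclidean fields on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Given a Gibbs measure of a Euclidean field on \(\R^2\), we compare two notions of Sobolev and BV function: one defined by approximation with cylinder functions, the other by integration by parts along smooth, compactly supported directions. We prove that they coincide whenever the interaction is local and satisfies a moment bound. It follows that the infinite-volume stochastic quantization operator of the \(P(\Phi)_2\) model is Markov unique for every polynomial \(P\) that is bounded below and every regular Gibbs state, at any coupling and also when phases coexist. For general \(P\), uniqueness was previously known only in a restricted class of extensions. The proof rests on the duality between relaxed energies and derivations with divergence, and uses no solution theory for the stochastic equation.
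\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{General overview}
The \(P(\Phi)_2\) fields are the basic interacting models of constructive field theory \cite{Sim,GRS,FS}. Their Gibbs states are probability measures \(\mm\) on the distributions over \(\R^2\), formally reversible for the stochastic quantization equation
\begin{equation}\label{eq:SQE}
\partial_t\phi=(\Delta-1)\phi-\wick{P'(\phi)}+\sqrt2\,\dot W,
\end{equation}
where \(\dot W\) is space-time white noise. Albeverio and R\"ockner \cite{AR} solved \eqref{eq:SQE} in 1991 by closing the form \(\int\|\D f\|^2\,\d\mm\), where \(f\) ranges over the algebra \(\A\) of cylinder functions and \(\D\) is the \(L^2(\R^2)\)-gradient. The generator of their diffusion extends the operator
\begin{equation}\label{eq:L}
\mathcal Lf={\rm tr}(\D^2f)-\big\langle(1-\Delta)\phi+\wick{P'(\phi)},\D f\big\rangle,\qquad f\in\A.
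\end{equation}
The \emph{Markov uniqueness problem} asks whether this is the only self-adjoint extension of \((\mathcal L,\A)\) in \(L^2(\mm)\) that generates a sub-Markovian semigroup. It goes back to the early 1990s; see \cite{RZ,Ebe,AMR,RZZ} and \cite[Remark 1.7]{ZZ}.
\medskip

The problem reduces to a theorem of Meyers--Serrin type: one has to approximate every weakly differentiable function of finite energy by cylinder functions \cite{AKuR,Ebe}. In infinite dimensions this can fail \cite{Ebe,AMR}. The classical criterion of R\"ockner and Zhang \cite{RZ} requires the non-Gaussian part of the drift to lie in the tangent space, which here is \(L^2(\R^2)\). The term \(\wick{P'(\phi)}\) violates this requirement twice, since it is not a function and it does not decay at infinity. The purpose of this paper is to overcome both obstructions.

\subsection{Contents of the paper}
We work with \emph{local Gibbs measures of order \(\kappa\)} (Definition \ref{def:gibbs}). Their logarithmic derivative is \((\Delta-1)\phi-J\), where \(J\) depends locally on \(\phi\) and its averages at scale \(r\) have moments of size \(r^{-\kappa}\). We assume no convexity, smallness, translation invariance or decay of correlations, and \(J\) is merely measurable in \(\phi\). For \(p\in[1,\infty)\) we consider two seminorms:
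\begin{itemize}
\item The seminorm \(\rH_p\), which is the relaxation of \(\|\D f\|_{L^p(\mm)}\) from \(\A\). It defines the spaces \(\rH^{1,p}\) and \(\BV_\rH\); see Definition \ref{def:H}.
\item The seminorm \(\rW_p\), obtained by testing against divergences of cylinder vector fields. It defines the spaces \(\rW^{1,p}\) and \(\BV_\rW\); see Definition \ref{def:W}.
\end{itemize}
We prove the following results.
\begin{itemize}
\item If \(\kappa<1/(1+\max\{p,2\})\), then \(\rH_p=\rW_p\) (Theorem \ref{thm:HW}).
\item If \(\kappa<1/3\), then the Dirichlet operator of \(\mm\) is Markov unique on \(\A\) (Theorem \ref{thm:MU}).
\item Let \(P\) be any polynomial that is bounded below and let \(\mm\) be any regular \(P(\Phi)_2\) state on \(\R^2\). Then \emph{the operator \eqref{eq:L} is Markov unique}, and \(\rH_p=\rW_p\) for all \(p\in[1,\infty)\) (Corollary \ref{cor:P}). The regular states include the weak-coupling states, the half-Dirichlet states and the pure phases \(\mm^\pm\), together with their convex combinations (Remark \ref{rmk:FS}).
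\end{itemize}
Example \ref{ex:nonlocal} shows that the locality of \(J\) cannot be omitted.

\subsection{Motivations and comparison with the previous literature}
Our strategy comes from the work of Pasqualetto and Sodini \cite{PS} on Lipschitz algebras in metric measure spaces, which builds on \cite{DiM,BBS,LP}. To prove that a small algebra is dense in energy, they combine two steps. Convex duality expresses the relaxed energy through the derivations with divergence that act on the algebra \cite[Theorem 4.8]{PS}. Each such derivation is then extended to a larger class of functions \cite[Theorem 4.5]{PS}. We take the first step from there (Proposition \ref{prop:duality}). Their extension step concerns Lipschitz functions, whereas we have to reach all bounded weakly differentiable functions (Theorem \ref{thm:ext}). This needs two further arguments.
\begin{itemize}
\item We condition a function \(u\) on a noisy observation of the field, which resolves a scale \(\delta\) on the disc \(B_R\) and fades away outside it. The Gaussian part of the drift then cancels exactly. Inside the disc, the interaction leaves an error which is the product of \(\delta^{-\kappa}\) and the error made in estimating \(u\). We show that weak differentiability alone makes the latter decay as a power of \(\delta\) (Proposition \ref{prop:rate}).
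\item Near \(\partial B_R\) the interaction has size \(\sqrt R\). Here it helps to test against one derivation at a time: a fixed derivation takes values in \(L^2(\R^2)\), so it has size \(1/\sqrt R\) near suitably chosen circles. This is where dimension two is decisive.
\end{itemize}
Conditional expectations were used for uniqueness problems in \cite{RZ,Ebe}. The identities for Gaussian observations that we need are standard in filtering and stochastic localization \cite{FKK,Eld}. The balance at the boundary is in the spirit of Holley and Stroock's argument for planar Ising dynamics \cite{HS}, and our weighted elliptic estimate is of Agmon type \cite{Agm}.
\medskip

Let us compare Corollary \ref{cor:P} with the closest earlier results.
\begin{itemize}
\item Uniqueness is known in finite volume with regularised noise \cite{RZ,LR}, and in infinite volume in one space dimension \cite{KR}.
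\item For \eqref{eq:SQE} itself, R\"ockner, Zhu and Zhu \cite{RZZ} used the pathwise theory of \cite{DPD03,MW} to prove \emph{restricted} Markov uniqueness, that is, uniqueness among the extensions whose Dirichlet form is quasi-regular. We remove this restriction.
\item For the \emph{quartic} interaction, maximal dissipativity was proved on the torus by Da Prato and Debussche \cite{DPD20}. Very recently Nagoji \cite{Nag} proved it on the plane, for the infinite-volume measure specified there. Our result covers all polynomials and all regular states, as well as the exponents \(p\neq2\) and BV functions.
\end{itemize}
Maximal dissipativity is a stronger property than Markov uniqueness, and we do not prove it. In particular, we leave open the essential self-adjointness of \eqref{eq:L} for general \(P\).

\section{Preliminaries}
We set \(\DD\coloneqq C^\infty_c(\R^2)\), \(\HH\coloneqq L^2(\R^2)\) and \(\sfL\coloneqq1-\Delta\). The symbols \(\langle\cdot,\cdot\rangle\) and \(\|\cdot\|\) refer to \(\HH\). The symbol \(\|\cdot\|_m\) denotes the \(L^m\)-norm of a real or \(\HH\)-valued random variable. We write \(B_r(x)\) for open discs and \(B_r\coloneqq B_r(0)\). Throughout, \(p\in[1,\infty)\) and \(q\in(1,\infty]\) are conjugate exponents. For each \(M>0\) we fix a truncation \(\zeta_M\in C_b^\infty(\R)\) with \(0\leq\zeta_M'\leq1\) and \(\zeta_M(t)=t\) for \(|t|\leq M\).

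\subsection{Local Gibbs measures}
Let \(\X\coloneqq\DD'\), with the \(\sigma\)-algebra generated by the maps \(\phi\mapsto\phi(h)\), \(h\in\DD\). For an open set \(U\subseteq\R^2\), let \(\F_U\) be generated by those with \(h\in C_c^\infty(U)\). Measurability is always understood up to null sets. The algebra \(\A\) of \textbf{cylinder functions} consists of all
\[
f(\phi)=\Psi(\phi(h_1),\ldots,\phi(h_l)),\qquad\Psi\in C^\infty_b(\R^l),\quad h_1,\ldots,h_l\in\DD.
\]
We put \(\D f\coloneqq\sum_i\partial_i\Psi(\phi(h_1),\ldots,\phi(h_l))\,h_i\) and \(\partial_hf\coloneqq\langle\D f,h\rangle\).

\begin{definition}[Local Gibbs measure]\label{def:gibbs}
Let \(\kappa\in(0,1/2)\). A probability measure \(\mm\) on \(\X\) is a \textbf{local Gibbs measure of order \(\kappa\)} if there is a measurable map \(J\colon\X\to\X\) with the following properties.
\begin{itemize}
\item[\(\rm i)\)] For every \(m<\infty\) there is a constant \(C_m\) such that
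\[
\|\phi(h)\|_m\leq C_m\|h\|,\qquad\|J(h)\|_m\leq C_m\,r^{2-\kappa}\sup|h|
\]
whenever \(h\in\DD\) is supported in a disc of radius \(r\leq1\).
\item[\(\rm ii)\)] \(J(h)\) is \(\F_U\)-measurable whenever \(U\) is open and \(h\in C_c^\infty(U)\).
\item[\(\rm iii)\)] Setting \(\beta(h)\coloneqq\phi(\sfL h)+J(h)\), we have
\[
\int\partial_hf\,\d\mm=\int f\,\beta(h)\,\d\mm\quad\text{ for all }f\in\A\text{ and }h\in\DD.
\]
\end{itemize}
\end{definition}

Let \(\gamma\) be the free field, i.e.\ the centred Gaussian measure on \(\X\) with covariance \(\sfL^{-1}\). By scaling, the choice of unit mass is no restriction. Along a suitable sequence of compactly supported mollifiers, the Wick powers of the mollified field converge \(\gamma\)-a.s.\ in \(\DD'\) to \(\wick{\phi^j}\). Hence \(\wick{\phi^j}\) is defined, and satisfies ii), under every measure that is locally absolutely continuous with respect to \(\gamma\).

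\begin{definition}[Regular state]\label{def:state}
Let \(P\) be a polynomial that is bounded below. A probability measure \(\mm\) on \(\X\) is a \textbf{regular \(P(\Phi)_2\) state} if:
\begin{itemize}
\item[\(\rm a)\)] For some \(\theta>1\), the restrictions of \(\mm\) to \(\F_{B_2(z)}\) have densities with respect to \(\gamma\) that are bounded in \(L^\theta(\gamma)\), uniformly in \(z\in\R^2\).
\item[\(\rm b)\)] Definition \ref{def:gibbs} iii) holds with \(J=\wick{P'(\phi)}\).
\end{itemize}
\end{definition}

\begin{remark}\label{rmk:FS}{\rm
Condition b) is the infinitesimal form of the Dobrushin--Lanford--Ruelle equations and follows from them; see \cite{GRS} and \cite[Section 7]{AR}. Fr\"ohlich and Simon \cite{FS} constructed, for every \(P\) bounded below, two translation-invariant clustering states \(\mm^\pm\) (possibly equal) that satisfy these equations. They also proved that these states, as well as the weak-coupling and half-Dirichlet states, have local densities in \(L^\theta(\gamma)\) for every \(\theta<\infty\). All these states are therefore regular. Moreover, the regular states form a convex set.
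\fr}\end{remark}

\begin{proposition}\label{prop:P}
A regular \(P(\Phi)_2\) state is a local Gibbs measure of every order \(\kappa\in(0,1/2)\).
\end{proposition}
\begin{proof}
Only i) has to be checked. Let \(h\) be supported in a disc of radius \(r\leq1\), and let \(K\) be the kernel of \(\sfL^{-1}\). Condition a), H\"older's inequality and the equivalence of moments in a Gaussian chaos give
\[
\|\wick{\phi^j}(h)\|_m^2\leq C\|\wick{\phi^j}(h)\|_{L^2(\gamma)}^2=C\,j!\iint h(x)h(x')K(x-x')^j\,\d x\,\d x'.
\]
Since \(0\leq K(x)\leq C(1+|\log|x||)\), the right-hand side is at most \(Cr^4(1+|\log r|)^j\sup|h|^2\). For \(j=1\) it is also at most \(C\|h\|^2\).
\end{proof}

From now on, \(\mm\) is a local Gibbs measure of order \(\kappa\). All constants may depend on \(\mm\).

\subsection{The interaction at a variable scale}
For a Lipschitz function \(\omega\) on \(\R^2\), we write \(\Lambda_\omega k\coloneqq(k,\nabla(\omega k))\), where \(\nabla\) is the spatial gradient.

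\begin{lemma}\label{lem:rep}
Let \(\omega\colon\R^2\to(0,1]\) be \(1\)-Lipschitz with \(\inf\omega>0\). Then there is a jointly measurable \(\R^3\)-valued random field \(\Xi\) such that
\begin{equation}\label{eq:rep}
J(k)=\int\Xi\cdot\Lambda_\omega k\,\d x\quad\text{ for every }k\in\DD.
\end{equation}
Moreover, \(\Xi(x)\) is \(\F_{B_{\omega(x)}(x)}\)-measurable and \(\|\Xi(x)\|_m\leq C\omega(x)^{-\kappa}\) for every \(m<\infty\), with \(C\) independent of \(x\) and \(\omega\).
\end{lemma}
\begin{proof}
Fix \(\rho_0\in C_c^\infty(B_1)\) with \(\int\rho_0=1\). Define the vector fields \(\rho_1(z)\coloneqq z\rho_0(z)\) and \(\rho_2\coloneqq-2\rho_1-(z\cdot\nabla)\rho_1\), and put
\[
J_i(r,x)\coloneqq J\big(r^{-2}\rho_i((\cdot-x)/r)\big),\qquad i=0,1,2.
\]
These functions are smooth in \((r,x)\), with \(\partial_rJ_0=\nabla_x\cdot J_1\) and \(r\partial_rJ_1=J_2\). By i), we have \(\|J_i(r,x)\|_m\leq Cr^{-\kappa}\) for \(r\leq1\).

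For \(t\in(0,1]\) let \(\Theta(t)\coloneqq\int k(x)J_0(t\omega(x),x)\,\d x\). Then \(\Theta(t)=J(k_t)\), where
\[
k_t(z)\coloneqq\int k(x)\,(t\omega(x))^{-2}\rho_0\Big(\frac{z-x}{t\omega(x)}\Big)\d x.
\]
Only points with \(|\omega(x)-\omega(z)|\leq t\) contribute to this integral. Hence \(k_t\to k\) uniformly as \(t\to0\), with supports in a fixed compact set, and i) gives \(\Theta(t)\to J(k)\) in \(L^m(\mm)\). The chain rule and an integration by parts give
\[
\Theta'(t)=\int\omega k\,(\nabla_x\cdot J_1)(t\omega,x)\,\d x=-\int\big(\nabla(\omega k)\cdot J_1(t\omega,x)+k\,\nabla\omega\cdot J_2(t\omega,x)\big)\,\d x.
\]
Thus \eqref{eq:rep} holds with
\[
\Xi(x)\coloneqq\Big(J_0(\omega(x),x)+\int_0^1\nabla\omega(x)\cdot J_2(t\omega(x),x)\,\d t,\ \int_0^1J_1(t\omega(x),x)\,\d t\Big).
\]
The moment bound holds because \(\kappa<1\), and the measurability follows from ii).
\end{proof}

Let \(\KK\) be the space of all \(k\in H^2(\R^2)\) with \(\|e^{|x|/4}(|k|+|\nabla k|+|\Delta k|)\|<\infty\). Cutting off and mollifying, we see that \(\DD\) is dense in \(\KK\). By i) and a partition of unity, \(\|\phi(h)\|_m\leq C\|e^{|x|/4}h\|\), so \(\phi(h)\) is defined by continuity whenever the right-hand side is finite. Lemma \ref{lem:rep} with \(\omega\equiv1\) then shows that \(J\) and \(\beta\) extend to continuous linear maps \(\KK\to L^m(\mm)\). By density, \eqref{eq:rep} holds for all \(k\in\KK\).

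\subsection{Derivations}
\begin{definition}[Derivation with divergence]
We denote by \(\Der^q\) the space of all \(b\in L^q(\mm;\HH)\) for which there exists \(\div(b)\in L^q(\mm)\) such that
\[
\int\langle b,\D f\rangle\,\d\mm=-\int f\,\div(b)\,\d\mm\quad\text{ for every }f\in\A.
\]
\end{definition}

Such a \(b\) acts on \(\A\) as the derivation \(f\mapsto\langle b,\D f\rangle\). A \textbf{cylinder field} is a finite sum \(a=\sum_jf_jh_j\) with \(f_j\in\A\) and \(h_j\in\DD\). By iii), it belongs to \(\Der^q\) for every \(q<\infty\), with
\[
\div(a)=\sum_j\big(\partial_{h_j}f_j-f_j\,\beta(h_j)\big).
\]
For cylinder fields, \(\|a\|_\infty\) denotes the supremum of \(\|a\|\) over all of \(\X\). The \textbf{Dirichlet operator} of \(\mm\) is \(\mathcal Lf\coloneqq\div(\D f)\), \(f\in\A\). For a \(P(\Phi)_2\) state it is the operator \eqref{eq:L}.

\section{Sobolev and BV spaces}
\subsection{The spaces \texorpdfstring{\(\rH^{1,p}\) and \(\BV_\rH\)}{H1p and BVH}}
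\begin{definition}[Spaces via relaxation]\label{def:H}
For \(u\in L^p(\mm)\) we set
\[
\rH_p(u)\coloneqq\inf\Big\{\liminf_{n\to\infty}\|\D f_n\|_p\;\Big|\;(f_n)_n\subseteq\A,\ f_n\to u\text{ in }L^p(\mm)\Big\}.
\]
The set \(\{\rH_p<\infty\}\) is denoted by \(\rH^{1,p}\) if \(p>1\), and by \(\BV_\rH\) if \(p=1\).
\end{definition}

For \(p>1\), the operator \(\D\) is closable by iii), and Mazur's lemma shows that \(\rH^{1,p}\) is the domain of its closure. In particular, \(\rH_2^2\) is the Dirichlet form of the Friedrichs extension of \((\mathcal L,\A)\). The next statement is the duality of \cite[Theorem 4.8]{PS} in our setting.

\begin{proposition}\label{prop:duality}
For every \(u\in L^p(\mm)\) it holds that
\[
\rH_p(u)=\sup\Big\{\int u\,\div(b)\,\d\mm\;\Big|\;b\in\Der^q,\ \|b\|_q\leq1\Big\}.
\]
\end{proposition}
\begin{proof}
The functional \(\rH_p\) is the lower semicontinuous envelope of a sublinear functional. By the Fenchel--Moreau theorem, \(\rH_p(u)\) is the supremum of \(\int uw\,\d\mm\) over those \(w\in L^q(\mm)\) that satisfy \(\int fw\,\d\mm\leq\|\D f\|_p\) for all \(f\in\A\). For such a \(w\), the map \(\D f\mapsto-\int fw\,\d\mm\) is a well-defined linear functional of norm at most \(1\) on a subspace of \(L^p(\mm;\HH)\). The Hahn--Banach theorem represents it by some \(b\) with \(\|b\|_q\leq1\), and then \(w=\div(b)\). Conversely, every such divergence is an admissible \(w\).
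\end{proof}

\subsection{The spaces \texorpdfstring{\(\rW^{1,p}\) and \(\BV_\rW\)}{W1p and BVW}}
Divergences of cylinder fields have all moments but are unbounded in general. We therefore work in \(L^{1+}\coloneqq\bigcup_{r>1}L^r(\mm)\), which is a restriction only for \(p=1\).

\begin{definition}[Spaces via integration by parts]\label{def:W}
For \(u\in L^p(\mm)\cap L^{1+}\) we set
\[
\rW_p(u)\coloneqq\sup\Big\{\int u\,\div(a)\,\d\mm\;\Big|\;a\text{ is a cylinder field},\ \|a\|_q\leq1\Big\}.
\]
The set \(\{\rW_p<\infty\}\) is denoted by \(\rW^{1,p}\) if \(p>1\), and by \(\BV_\rW\) if \(p=1\).
\end{definition}

For \(p>1\), the space \(\rW^{1,p}\) consists of the functions whose weak derivatives along \(\DD\) are represented by an element of \(L^p(\mm;\HH)\). Clearly \(\rW_1\leq\rW_p\). We also have
\begin{equation}\label{eq:easy}
\rW_p(u)\leq\rH_p(u)\quad\text{ for every }u\in L^p(\mm)\cap L^{1+}.
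\end{equation}
Indeed, if \(\A\ni f_n\to u\) in \(L^p(\mm)\), then \(\A\ni\zeta_M(f_n)\to\zeta_M(u)\) in \(L^2(\mm)\). Hence \(\int\zeta_M(u)\div(a)\,\d\mm\leq\|a\|_q\liminf_n\|\D f_n\|_p\), and we can let \(M\to\infty\).

\section{Noisy observations}
\subsection{Conditional integration by parts}
\begin{definition}[Observation]
An \textbf{observation} is a finite or countable family \((e_\alpha)_{\alpha\in I}\subseteq\DD\), supported in a common compact set, such that
\[
Sh\coloneqq\sum_{\alpha\in I}\langle e_\alpha,h\rangle e_\alpha
\]
defines a bounded operator on \(\HH\), called its \textbf{precision}. Given \(\phi\) with law \(\mm\) and independent standard Gaussian variables \((\xi_\alpha)_\alpha\) that are independent of \(\phi\), we put
\[
y_\alpha\coloneqq\phi(e_\alpha)+\xi_\alpha,\qquad\G\coloneqq\sigma(y_\alpha:\alpha\in I).
\]
\end{definition}

We regard functions on \(\X\) as random variables by evaluating them at \(\phi\). A \textbf{\(\G\)-field} is a finite sum \(k=\sum_j\eta_jk_j\), with \(k_j\in\KK\) and \(\G\)-measurable coefficients \(\eta_j\). Linear expressions in \(k\) are evaluated termwise; for instance, \(J(k)\coloneqq\sum_j\eta_jJ(k_j)\).

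Two elementary facts will be used repeatedly. First, let \(\eta\) be a bounded Borel function of finitely many \(y_\alpha\). Then \(T\eta\coloneqq\E[\eta|\phi]\) is a Gaussian convolution evaluated at the corresponding \(\phi(e_\alpha)\), so that
\begin{equation}\label{eq:T}
T\eta\in\A,\qquad\D(T\eta)=\sum_{\alpha\in I}\E[\eta\,\xi_\alpha|\phi]\,e_\alpha.
\end{equation}
Second, let \(I\) be finite and \(u\in L^{1+}\). By Bayes' formula, the conditional law of \(\phi\) given \(\G\) is proportional to \(\exp(-\frac12\sum_\alpha(y_\alpha-\phi(e_\alpha))^2)\,\mm\). Hence \(g\coloneqq\E[u|\G]\) is a smooth function of \(y\), and
\begin{equation}\label{eq:bayes}
\frac{\partial g}{\partial y_\alpha}=\Cov(u,\phi(e_\alpha)|\G).
\end{equation}

\begin{lemma}\label{lem:ibp}
Fix an observation with precision \(S\).
\begin{itemize}
\item[\(\rm i)\)] Let \(u\in L^p(\mm)\cap L^{1+}\) satisfy \(\rW_p(u)<\infty\), and let \(g\coloneqq\E[u|\G]\). Then
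\begin{equation}\label{eq:key}
\Big|\E\big[(u-g)\big(\phi((\sfL+S)k)+J(k)\big)\big]\Big|\leq\rW_p(u)\,\|k\|_q
\end{equation}
for every \(\G\)-field \(k\) with bounded coefficients. If \(u\) is bounded, then coefficients in \(L^q\) are allowed.
\item[\(\rm ii)\)] Let \(k\in\KK\) and \(h\coloneqq(\sfL+S)k\). Then
\[
\Var(\phi(h)|\G)^{1/2}\leq\langle h,k\rangle^{1/2}+\E[J(k)^2|\G]^{1/2}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
For \(k\in\KK\) put \(Z(k)\coloneqq\beta(k)-\sum_\alpha\langle e_\alpha,k\rangle\xi_\alpha\). Substituting \(\xi_\alpha=y_\alpha-\phi(e_\alpha)\), we get
\begin{equation}\label{eq:Z}
Z(k)=\phi((\sfL+S)k)+J(k)-\sum_\alpha\langle e_\alpha,k\rangle y_\alpha.
\end{equation}
The last series converges in every \(L^m\) with \(m<\infty\), and its sum is \(\G\)-measurable.

Consider first \(k=\sum_j\eta_jk_j\), where \(k_j\in\DD\) and the \(\eta_j\) are bounded functions of finitely many \(y_\alpha\). By \eqref{eq:T}, \(a\coloneqq\sum_j(T\eta_j)k_j\) is a cylinder field with \(\div(a)=-\E[Z(k)|\phi]\). Jensen's inequality gives \(\|a\|_q\leq\|k\|_q\); for \(q=\infty\) we also use that the law of finitely many \(y_\alpha\) is equivalent to the Lebesgue measure. Therefore
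\begin{equation}\label{eq:Z2}
|\E[uZ(k)]|\leq\rW_p(u)\|k\|_q,\qquad\E[fZ(k)]=\E[\langle\D f,k\rangle]\quad\text{ for every }f\in\A.
\end{equation}
Both relations extend to \(k_j\in\KK\) by density. They extend to all bounded \(\G\)-measurable coefficients by martingale convergence, since conditioning on finitely many \(y_\alpha\) does not increase \(\|k\|_q\).

The choice \(f=1\) gives \(\E[Z(k)|\G]=0\). Hence \(\E[uZ(k)]=\E[(u-g)Z(k)]\), and \eqref{eq:key} follows from \eqref{eq:Z}. If \(u\) is bounded, coefficients in \(L^q\) are handled by truncation, as \(q>1\).

To prove ii), we approximate \(\phi(h)\) by cylinder functions in the second relation of \eqref{eq:Z2}, obtaining \(\E[\phi(h)Z(k)|\G]=\langle h,k\rangle\). By \eqref{eq:Z}, this means that
\[
\Var(\phi(h)|\G)+\Cov(\phi(h),J(k)|\G)=\langle h,k\rangle.
\]
The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

Next we extend derivations from \(\A\) to the functions \(\E[g|\phi]\).

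\begin{lemma}\label{lem:Gamma}
Fix an observation with precision \(S\). Let \(u\in L^\infty(\mm)\) and \(g\coloneqq\E[u|\G]\). Then there exists \(\Gamma\in L^\infty(\mm;\HH)\) such that
\begin{align}
\label{eq:G1}\langle\Gamma,h\rangle&=\E\big[\Cov(u,\phi(Sh)|\G)\,\big|\,\phi\big]&&\text{ for every }h\in\HH,\\
\label{eq:G2}\E[g\,\div(b)]&=-\int\langle b,\Gamma\rangle\,\d\mm&&\text{ for every }b\in\Der^q.
\end{align}
\end{lemma}
\begin{proof}
Put \(\Gamma\coloneqq\sum_\alpha\E[g\,\xi_\alpha|\phi]e_\alpha\). For any bounded random variable \(w\), Bessel's inequality gives
\[
\Big\|\sum_\alpha\E[w\,\xi_\alpha|\phi]e_\alpha\Big\|^2\leq\|S\|_{\rm op}\,\E[w^2|\phi].
\]
In particular, \(\Gamma\) is bounded. Let \(\G'\) be generated by the \(y_\alpha\) with \(\alpha\) in a finite set \(I'\), and let \(g'\coloneqq\E[u|\G']\). As \(I'\) exhausts \(I\), we have \(g'\to g\) boundedly. Hence \(Tg'\to\E[g|\phi]\) and \(\D(Tg')\to\Gamma\) in \(L^p\), by \eqref{eq:T}. Testing the definition of \(\div(b)\) with \(Tg'\in\A\), we obtain \eqref{eq:G2}.

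For \(\alpha\in I'\), Gaussian integration by parts and \eqref{eq:bayes} yield
\[
\E[g'\xi_\alpha|\phi]=\E\big[\Cov(u,\phi(e_\alpha)|\G')\,\big|\,\phi\big].
\]
By martingale convergence, the same holds for \(g\) and \(\G\). Multiplying by \(\langle e_\alpha,h\rangle\) and summing over \(\alpha\), we get \eqref{eq:G1}.
\end{proof}

\begin{lemma}\label{lem:trunc}
For every \(u\in L^p(\mm)\cap L^{1+}\) and \(M>0\), it holds that \(\rW_p(\zeta_M(u))\leq\rW_p(u)\).
\end{lemma}
\begin{proof}
We may assume \(\rW_p(u)<\infty\). Write \(\zeta\coloneqq\zeta_M\), and fix \(r\in(1,\infty)\) with \(u\in L^r(\mm)\). Take a cylinder field \(a=\sum_jf_jh_j\), where \(f_j=\Psi_j(\phi(v_1),\ldots,\phi(v_l))\) with \(v_1,\ldots,v_l\) linearly independent. Complete these to a sequence \((v_i)_i\) with dense span in \(\DD\). For \(N\geq l\), consider the observation \((Nv_i)_{i\leq N}\), and put \(g_N\coloneqq\E[u|\G]\). Since \(y_i/N\to\phi(v_i)\) and the cylinder functions built on \((v_i)_i\) are dense in \(L^r(\mm)\), we have \(g_N\to u\) in \(L^r\).

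For a smooth function \(\eta\) of \(y\), write \(\partial_h\eta\coloneqq\sum_i\langle Nv_i,h\rangle\,\partial\eta/\partial y_i\). If \(\eta\) is bounded and has integrable gradient, then \(\E[\eta Z(h)]=0\) and Gaussian integration by parts give
\begin{equation}\label{eq:yibp}
\E[\partial_h\eta]=\E[\eta\,\beta(h)].
\end{equation}
Let \(\eta_j\coloneqq\Psi_j(y_1/N,\ldots,y_l/N)\). Then \(\eta_j\to f_j\) and \(\partial_{h_j}\eta_j\to\partial_{h_j}f_j\) boundedly. The \(\G\)-field \(k\coloneqq\zeta'(g_N)\sum_j\eta_jh_j\) satisfies \(\limsup_N\|k\|_q\leq\|a\|_q\) and \(\E[(u-g_N)\beta(k)]\to0\). By \eqref{eq:bayes} and \eqref{eq:yibp},
\[
\E[(u-g_N)\phi(Sk)]=\sum_j\E[\eta_j\,\partial_{h_j}\zeta(g_N)]=\sum_j\E\big[\zeta(g_N)\big(\eta_j\beta(h_j)-\partial_{h_j}\eta_j\big)\big].
\]
The right-hand side converges to \(-\int\zeta(u)\div(a)\,\d\mm\), so the claim follows from \eqref{eq:key}.
\end{proof}

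\subsection{Observations adapted to a disc}\label{s:disc}
Fix \(\eps\in(0,1/4]\) and \(R\geq1\). For integers \(n\geq0\) define
\[
\omega_\infty(x)\coloneqq\min\{1,\eps(|x|-R)^+\},\qquad\omega_n\coloneqq\max\{2^{-n},\omega_\infty\},\qquad s_n\coloneqq\omega_n^{-2}-1.
\]
Each \(\omega_n\) is \(\eps\)-Lipschitz and \(s_0=0\). The continuous function \(\sigma_n\coloneqq s_{n+1}-s_n\) is positive exactly on the disc \(U_n\coloneqq\{\omega_\infty<2^{-n}\}\), on which \(\omega_n=2^{-n}\). It satisfies \(0\leq\sigma_n\leq3\cdot4^n\), with \(\sigma_n=3\cdot4^n\) on \(B_R\). Note that \(U_0=B_{R+1/\eps}\).

For each \(n\), choose an orthonormal basis \((e_\alpha)_{\alpha\in I_n}\subseteq C_c^\infty(U_n)\) of \(L^2(U_n,\sigma_n^{-1}\d x)\), with disjoint index sets \(I_n\). Expanding \(\sigma_nh\) in this basis gives
\[
\sum_{\alpha\in I_n}\langle e_\alpha,h\rangle e_\alpha=\sigma_nh\quad\text{ for every }h\in\HH.
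\]
Thus the observation indexed by \(I_0\cup\ldots\cup I_{n-1}\) has as its precision the multiplication by \(s_n\). Let \(\G_n\) be its \(\sigma\)-algebra, and let \(\G_\infty\coloneqq\bigvee_n\G_n\). If \(h\in C_c^\infty(B_R)\), then \((3\cdot4^n)^{-1}\sum_{\alpha\in I_n}\langle e_\alpha,h\rangle y_\alpha\) differs from \(\phi(h)\) by a centred Gaussian variable of variance \(\|h\|^2/(3\cdot4^n)\). Consequently,
\begin{equation}\label{eq:FinG}
\F_{B_R}\subseteq\G_\infty.
\end{equation}
We measure the size of \(h\in\HH\) near \(\partial B_R\) by the seminorm
\[
[h]_R\coloneqq\Big(\int_{B_{R+1/\eps}}e^{(|x|-R)/2}h^2\,\d x\Big)^{1/2}\leq e^{1/(4\eps)}\|h\|.
\]

\begin{lemma}\label{lem:elliptic}
For \(h\in\HH\) vanishing outside \(U_0\), let \(k=A_nh\in H^2(\R^2)\) be the solution of \((\sfL+s_n)k=\omega_n^{-2}h\). Then \(k\in\KK\) and
\begin{equation}\label{eq:contr}
\|k\|\leq(1-\eps^2)^{-1}\|h\|.
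\end{equation}
Moreover, \(J(k)=J^{\rm in}(k)+J^{\rm out}(k)\), where both terms are linear in \(k\), the term \(J^{\rm in}(k)\) is \(\F_{B_R}\)-measurable, and
\[
|J^{\rm in}(k)|\leq N^{\rm in}\|h\|,\qquad|J^{\rm out}(k)|\leq N^{\rm out}[h]_R.
\]
The random variables \(N^{\rm in}\) and \(N^{\rm out}\) do not depend on \(h\). For every \(m<\infty\) they satisfy
\[
\|N^{\rm in}\|_m\leq CR\,2^{n\kappa},\qquad\|N^{\rm out}\|_m\leq C\sqrt R,
\]
where \(C\) depends on \(m\) and \(\eps\), but not on \(n\) or \(R\).
\end{lemma}
\begin{proof}
Write \(\omega\coloneqq\omega_n\) and \(\delta\coloneqq2^{-n}\). The equation reads \(-\Delta k+\omega^{-2}k=\omega^{-2}h\). Let \(\psi\) be bounded and \(\ell\)-Lipschitz with \(\ell\leq1/4\), and put \(w\coloneqq\omega e^\psi\). Testing with \(w^2k\), we get
\[
\|\nabla(wk)\|^2-\|k\nabla w\|^2+\|e^\psi k\|^2=\langle e^\psi h,e^\psi k\rangle.
\]
Since \(|\nabla w|\leq(\eps+\ell)e^\psi\), it follows that
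\[
\|\nabla(wk)\|^2+\big(1-(\eps+\ell)^2\big)\|e^\psi k\|^2\leq\|e^\psi h\|\,\|e^\psi k\|.
\]
The choice \(\psi=0\) gives \eqref{eq:contr}. In general, we obtain \(\|e^\psi k\|\leq\frac43\|e^\psi h\|\) and \(\|\nabla(wk)\|^2\leq\frac43\|e^\psi h\|^2\). As \(e^\psi\nabla(\omega k)=\nabla(wk)-wk\nabla\psi\), this implies \(\|e^\psi\Lambda_\omega k\|\leq3\|e^\psi h\|\). We apply the last estimate with \(\psi=0\) and with the truncations of \(\psi_R\coloneqq(|x|-R)/4\), finding
\begin{equation}\label{eq:agmon}
\|\Lambda_\omega k\|\leq3\|h\|,\qquad\|e^{\psi_R}\Lambda_\omega k\|\leq3[h]_R.
\end{equation}
Together with \(\omega\geq\delta\) and \(\Delta k=\omega^{-2}(k-h)\), this shows that \(k\in\KK\).

Let \(\Xi\) be given by Lemma \ref{lem:rep}. Define \(J^{\rm in}(k)\) and \(J^{\rm out}(k)\) as the parts of the integral \eqref{eq:rep} over \(\{|x|\leq R-\delta\}\) and \(\{|x|>R-\delta\}\), respectively. On the first set we have \(B_{\omega(x)}(x)\subseteq B_R\), which gives the measurability. By \eqref{eq:agmon}, we can take
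\[
(N^{\rm in})^2\coloneqq9\int_{|x|\leq R-\delta}|\Xi|^2\,\d x,\qquad(N^{\rm out})^2\coloneqq9\int_{|x|>R-\delta}e^{-2\psi_R}|\Xi|^2\,\d x.
\]
For \(m\geq2\), Minkowski's inequality yields \(\|N^{\rm in}\|_m^2\leq CR^2\delta^{-2\kappa}\) and
\[
\|N^{\rm out}\|_m^2\leq CR\,\delta^{1-2\kappa}+C\int_0^\infty e^{-t/2}\min\{1,\eps t\}^{-2\kappa}(R+t)\,\d t\leq CR,
\]
because \(\kappa<1/2\).
\end{proof}

The following rate of convergence will compensate for the growth of \(N^{\rm in}\).

\begin{proposition}\label{prop:rate}
Let \(u\in L^\infty(\mm)\) satisfy \(\rW_1(u)<\infty\), and put \(g_n\coloneqq\E[u|\G_n]\) for \(n\leq\infty\). Then
\[
\|g_\infty-g_n\|_2^2\leq C\,2^{-n(1-\kappa)},
\]
where \(C\) depends on \(u\), \(\eps\) and \(R\), but not on \(n\).
\end{proposition}
\begin{proof}
Let \(\delta\coloneqq2^{-n}\). Since martingale increments are orthogonal, it suffices to prove that \(\|g_{n+1}-g_n\|_2^2\leq C\delta^{1-\kappa}\). We do so by adding a finite part \(I'\subseteq I_n\) of the next observation continuously in time.

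Put \(x\coloneqq(\phi(e_\alpha))_{\alpha\in I'}\) and \(Y_t\coloneqq tx+\xi_t\), where \((\xi_t)_{t\in[0,1]}\) is a Brownian motion in \(\R^{I'}\) that is independent of \((\phi,\G_n)\) and ends at \((\xi_\alpha)_{\alpha\in I'}\). Given \(\G_n\) and \((Y_{t'})_{t'\leq t}\), the law of \(\phi\) is proportional to \(\exp(Y_t\cdot x-t|x|^2/2)\) times its law given \(\G_n\). Hence, letting \(\mathcal H_t\coloneqq\G_n\vee\sigma(Y_t)\), the process \(M_t\coloneqq\E[u|\mathcal H_t]\) is a bounded martingale. Given \(\G_n\), it is a smooth function of \((t,Y_t)\) for \(t>0\), with gradient \(c_t\coloneqq\Cov(u,x|\mathcal H_t)\) in the second variable. It\^o's formula gives the usual filtering identity
\begin{equation}\label{eq:filter}
\|M_1-g_n\|_2^2=\int_0^1\E|c_t|^2\,\d t.
\end{equation}
As \(I'\) exhausts \(I_n\), we have \(M_1\to g_{n+1}\) in \(L^2\). It therefore remains to show that \(\E|c_t|^2\leq C\delta^{1-\kappa}\), uniformly in \(t\) and \(I'\).

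The \(\sigma\)-algebra \(\mathcal H_t\) comes from the observation obtained by adding \((\sqrt t\,e_\alpha)_{\alpha\in I'}\) to that of \(\G_n\). Its precision is \(S_t=s_n+t\sum_{\alpha\in I'}e_\alpha\otimes e_\alpha\). For \(v\in\R^{I'}\), put
\[
e_v\coloneqq\sum_{\alpha\in I'}v_\alpha e_\alpha,\qquad\tilde k_v\coloneqq(\sfL+s_n)^{-1}e_v=A_n(\delta^2e_v).
\]
The last equality holds because \(\omega_n=\delta\) on \(U_n\). Orthonormality and \(\sigma_n\leq3\delta^{-2}\) give \(\|e_v\|\leq\sqrt3\,\delta^{-1}|v|\). The matrix \(Q\coloneqq(\langle e_\alpha,(\sfL+s_n)^{-1}e_{\alpha'}\rangle)_{\alpha,\alpha'\in I'}\) is symmetric and non-negative, and \((\sfL+S_t)\tilde k_v=e_{(1+tQ)v}\). Thus
\[
k_v\coloneqq\tilde k_{(1+tQ)^{-1}v}\quad\text{ solves }\quad(\sfL+S_t)k_v=e_v.
\]
Since \(|(1+tQ)^{-1}v|\leq|v|\), Lemma \ref{lem:elliptic} gives
\begin{equation}\label{eq:kv}
\|k_v\|\leq C\delta|v|,\qquad\langle e_v,k_v\rangle\leq C|v|^2,\qquad|J(k_v)|\leq C\delta N|v|,
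\end{equation}
where \(N\coloneqq N^{\rm in}+N^{\rm out}\) satisfies \(\|N\|_2\leq C\delta^{-\kappa}\).

We apply \eqref{eq:key} with \(p=1\) to the \(\mathcal H_t\)-field \(k_v\), where \(v\coloneqq c_t/|c_t|\), and \(v\coloneqq0\) if \(c_t=0\). As \(\E[(u-M_t)\phi(e_v)]=\E|c_t|\), we obtain
\[
\E|c_t|\leq C\delta\,\rW_1(u)+C\delta\|u\|_\infty\E N\leq C\delta^{1-\kappa}.
\]
On the other hand, Lemma \ref{lem:ibp} ii) and \eqref{eq:kv} give
\[
|c_t|\leq\|u\|_\infty\sup_{|v|\leq1}\Var(\phi(e_v)|\mathcal H_t)^{1/2}\leq C+C\delta\,\E[N^2|\mathcal H_t]^{1/2}.
\]
Multiplying by \(|c_t|\) and using Young's inequality, we conclude that
\[
\E|c_t|^2\leq C\,\E|c_t|+C\delta^2\,\E N^2\leq C\delta^{1-\kappa}.\qedhere
\]
\end{proof}

\section{Equivalence results}
We now show that every derivation with divergence on \(\A\) can be tested against bounded weakly differentiable functions, with no loss in the constant.

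\begin{theorem}\label{thm:ext}
Let \(p\in[1,\infty)\), and let \(\mm\) be a local Gibbs measure of order \(\kappa<1/(1+\max\{p,2\})\). If \(u\in L^\infty(\mm)\) satisfies \(\rW_p(u)<\infty\), then
\[
\Big|\int u\,\div(b)\,\d\mm\Big|\leq\rW_p(u)\,\|b\|_q\quad\text{ for every }b\in\Der^q.
\]
\end{theorem}
\begin{proof}
Put \(\bar q\coloneqq\min\{q,2\}\), which is conjugate to \(\max\{p,2\}\). By the assumption on \(\kappa\), we can choose \(m,m'<\infty\) with
\begin{equation}\label{eq:exp}
\max\{p,2\}<m<\frac{1-\kappa}\kappa,\qquad\frac1m+\frac1{m'}+\frac1{\bar q}=1.
\end{equation}
Fix \(b\in\Der^q\) and \(\eps\in(0,1/4]\).
\smallskip

\emph{Step 1: choice of the radius.} By Fubini's theorem, \(\int_1^\infty[h]_R^2\,\d R\leq2e^{1/(2\eps)}\|h\|^2\) for every \(h\in\HH\). As \(\bar q\leq2\), Jensen's inequality gives, for every \(R_0\geq1\),
\[
\frac1{R_0}\int_{R_0}^{2R_0}\!\int[b]_R^{\bar q}\,\d\mm\,\d R\leq\Big(\frac{2e^{1/(2\eps)}}{R_0}\Big)^{\bar q/2}\|b\|_{\bar q}^{\bar q}.
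\]
Hence there are arbitrarily large radii \(R\) such that
\begin{equation}\label{eq:good}
\big\|[b]_R\big\|_{\bar q}\leq C_\eps R^{-1/2}\|b\|_q.
\end{equation}
We fix such an \(R\), use the observations of Section \ref{s:disc}, and write \(g_n\coloneqq\E[u|\G_n]\) for \(n\leq\infty\).
\smallskip

\emph{Step 2: the estimate at a fixed resolution.} Fix \(n<\infty\), and let \(\Gamma\) be given by Lemma \ref{lem:Gamma} for \(\G_n\). Let \(b_l\) be the projection of \(b\) onto the span of the first \(l\) vectors of an orthonormal basis of \(\HH\), and put \(\bar b_l\coloneqq\E[b_l|\G_n]\). By \eqref{eq:G1},
\[
\int\langle b_l,\Gamma\rangle\,\d\mm=\E[(u-g_n)\phi(s_n\bar b_l)].
\]
The \(\G_n\)-field \(k\coloneqq A_n((1-\omega_n^2)\bar b_l)\) solves \((\sfL+s_n)k=s_n\bar b_l\). Thus \eqref{eq:key} and \eqref{eq:contr} give
\[
\Big|\int\langle b_l,\Gamma\rangle\,\d\mm\Big|\leq\frac{\rW_p(u)\|b\|_q}{1-\eps^2}+\big|\E[(u-g_n)J(k)]\big|.
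\]
By \eqref{eq:FinG}, the variable \(J^{\rm in}(k)\) is \(\G_\infty\)-measurable, so that
\[
\E[(u-g_n)J(k)]=\E[(g_\infty-g_n)J^{\rm in}(k)]+\E[(u-g_n)J^{\rm out}(k)].
\]
We estimate these two terms by Lemma \ref{lem:elliptic} and H\"older's inequality with the exponents \(m,m',\bar q\). Here we use that \(0\leq1-\omega_n^2\leq1\) and \([\bar b_l]_R\leq\E[[b_l]_R|\G_n]\). Then we let \(l\to\infty\), noting that \(b_l\to b\) in \(L^{\bar q}(\mm;\HH)\). Recalling \eqref{eq:G2}, we arrive at
\begin{equation}\label{eq:main}
\big|\E[g_n\div(b)]\big|\leq\frac{\rW_p(u)\|b\|_q}{1-\eps^2}+CR\,2^{n\kappa}\|g_\infty-g_n\|_m\|b\|_q+C\sqrt R\,\|u-g_n\|_m\big\|[b]_R\big\|_{\bar q},
\end{equation}
with \(C\) independent of \(n\) and \(R\).
\smallskip

\emph{Step 3: passage to the limit.} Since \(u\) is bounded and \(\rW_1(u)\leq\rW_p(u)<\infty\), Proposition \ref{prop:rate} gives \(\|g_\infty-g_n\|_m\leq C_{u,\eps,R}\,2^{-n(1-\kappa)/m}\). By \eqref{eq:exp}, the second term on the right-hand side of \eqref{eq:main} vanishes as \(n\to\infty\). Using \eqref{eq:good} in the third term, we obtain
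\[
\big|\E[g_\infty\div(b)]\big|\leq\frac{\rW_p(u)\|b\|_q}{1-\eps^2}+C\|u-g_\infty\|_m\|b\|_q,
\]
with \(C\) independent of \(R\). By \eqref{eq:FinG}, we have \(\|u-g_\infty\|_m\leq2\|u-\E[u|\F_{B_R}]\|_m\), and this tends to \(0\) as \(R\to\infty\). We conclude by letting \(R\to\infty\) along the radii of Step 1, and then \(\eps\to0\).
\end{proof}

\begin{theorem}\label{thm:HW}
Let \(p\in[1,\infty)\), and let \(\mm\) be a local Gibbs measure of order \(\kappa<1/(1+\max\{p,2\})\). Then
\[
\rH_p(u)=\rW_p(u)\quad\text{ for every }u\in L^p(\mm)\cap L^{1+}.
\]
In particular, \(\rH^{1,p}=\rW^{1,p}\) if \(p>1\), and \(\BV_\rH\cap L^{1+}=\BV_\rW\) if \(p=1\).
\end{theorem}
\begin{proof}
In view of \eqref{eq:easy}, it is enough to show \(\rH_p(u)\leq\rW_p(u)\) when \(\rW_p(u)<\infty\). Proposition \ref{prop:duality}, Theorem \ref{thm:ext} and Lemma \ref{lem:trunc} give
\[
\rH_p(\zeta_M(u))\leq\rW_p(\zeta_M(u))\leq\rW_p(u).
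\]
Now let \(M\to\infty\) and use the lower semicontinuity of \(\rH_p\).
\end{proof}

\begin{theorem}\label{thm:MU}
Let \(\mm\) be a local Gibbs measure of order \(\kappa<1/3\). Then the Friedrichs extension is the only self-adjoint extension of \((\mathcal L,\A)\) in \(L^2(\mm)\) that generates a sub-Markovian semigroup.
\end{theorem}
\begin{proof}
The Friedrichs extension has this property, because \(\rH_2^2\) is a Dirichlet form. Let \(\mathcal E\) be the Dirichlet form of any such extension, set equal to \(+\infty\) outside its domain. It is lower semicontinuous and equals \(\|\D f\|_2^2\) on \(\A\), so \(\mathcal E\leq\rH_2^2\). By Lemma \ref{lem:max} in the appendix, \(\rW_2^2\leq\mathcal E\). Theorem \ref{thm:HW} therefore gives \(\mathcal E=\rH_2^2\).
\end{proof}

\begin{corollary}\label{cor:P}
Let \(P\) be a polynomial that is bounded below, and let \(\mm\) be a regular \(P(\Phi)_2\) state on \(\R^2\). Then the operator \eqref{eq:L} is Markov unique on \(\A\). Moreover, \(\rH^{1,p}=\rW^{1,p}\) for every \(p\in(1,\infty)\) and \(\BV_\rH\cap L^{1+}=\BV_\rW\), with equal seminorms.
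\end{corollary}
\begin{proof}
Combine Proposition \ref{prop:P} with Theorems \ref{thm:HW} and \ref{thm:MU}.
\end{proof}

Markov uniqueness on \(\A\) implies Markov uniqueness on every larger domain on which the Friedrichs extension agrees with \eqref{eq:L}. This includes the cylinder functions built on Schwartz test functions. We end with an example, modelled on the known counterexamples to Markov uniqueness \cite{Ebe}, which shows that condition ii) of Definition \ref{def:gibbs} is needed.

\begin{example}\label{ex:nonlocal}{\rm
The function \(w(x)\coloneqq(1+|x|^2)^{-1}\sin(|x|^2)\) belongs to \(\HH\setminus H^1(\R^2)\), and \(\sfL w\) is bounded. Let \(\mm\) be the law of \(\phi_0+\tau w\), where \(\phi_0\) has law \(\gamma\) and \(\tau\) is an independent standard Gaussian variable. Since \(w\notin H^1(\R^2)\), there are \(h_n\in\DD\) with \(\langle h_n,w\rangle=1\) and \(\langle h_n,\sfL^{-1}h_n\rangle\to0\). Hence \(\tau=\lim_n\phi(h_n)\) in \(L^2\), so \(\tau\) is a function of \(\phi\).

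Conditioning on \(\tau\), we see that iii) holds with \(J=-\tau\,\sfL w\) and that \(\rW_2(\sin\tau)=0\). Condition i) holds for every \(\kappa\). However, the constant field \(b=w\) belongs to \(\Der^2\), with \(\div(b)=-\tau\). Proposition \ref{prop:duality}, whose proof does not use ii), then gives
\[
\rH_2(\sin\tau)\geq\frac{\E[\tau\sin\tau]}{\|w\|}=\frac{e^{-1/2}}{\|w\|}>0.
\]
\fr}\end{example}

\appendix
\section{Markovian extensions and weak derivatives}
The following maximality property of the weak Sobolev space is classical \cite{AKuR,Ebe}. We include a proof that matches our definitions.

\begin{lemma}\label{lem:max}
Let \(\mathcal E\) be the Dirichlet form of a self-adjoint extension of \((\mathcal L,\A)\) whose semigroup \((P_t)_t\) is sub-Markovian. Then \(\rW_2(u)^2\leq\mathcal E(u)\) for every \(u\) in the domain of \(\mathcal E\).
\end{lemma}
\begin{proof}
Since \(\mathcal L1=0\), we have \(P_t1=1\). Let \(\pi_t\) be the symmetric probability measure on \(\X\times\X\) given by \(\int v\otimes w\,\d\pi_t=\int v\,P_tw\,\d\mm\). By the spectral theorem,
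\[
\frac1{2t}\int(u(\phi')-u(\phi))^2\,\d\pi_t\leq\mathcal E(u).
\]
Every cylinder field can be written as \(a=\sum_iv_i\,\D f_i\) with \(v_i,f_i\in\A\), because
\[
h=\cos\phi(h)\,\D\sin\phi(h)-\sin\phi(h)\,\D\cos\phi(h).
\]
Consider the antisymmetric function
\[
\Psi(\phi,\phi')\coloneqq\frac12\sum_i\big(v_i(\phi)+v_i(\phi')\big)\big(f_i(\phi')-f_i(\phi)\big),
\]
which lies in the algebraic tensor product \(\A\otimes\A\). Let \(\mathcal L'\) denote \(\mathcal L\) acting on \(\phi'\). On the diagonal we have \(\Psi=0\), \(\mathcal L'\Psi=\div(a)\) and \(\mathcal L'(\Psi^2)=2\|a\|^2\). As \(t^{-1}(P_tf-f)\to\mathcal Lf\) in \(L^2(\mm)\) for every \(f\in\A\), it follows that
\[
\frac1t\int u(\phi)\Psi\,\d\pi_t\to\int u\,\div(a)\,\d\mm,\qquad\frac1{2t}\int\Psi^2\,\d\pi_t\to\|a\|_2^2\qquad\text{ as }t\to0.
\]
By antisymmetry, the first expression equals \(\frac1{2t}\int(u(\phi)-u(\phi'))\Psi\,\d\pi_t\). The Cauchy--Schwarz inequality now yields \(|\int u\,\div(a)\,\d\mm|\leq\mathcal E(u)^{1/2}\|a\|_2\).
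\end{proof}

\begin{thebibliography}{99}
\bibitem{Agm} S.~Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.
\bibitem{AKuR} S.~Albeverio, S.~Kusuoka and M.~R\"ockner, \emph{On partial integration in infinite-dimensional space and applications to Dirichlet forms}, J. London Math. Soc. (2) 42 (1990), 122--136.
\bibitem{AMR} S.~Albeverio, Z.-M.~Ma and M.~R\"ockner, \emph{Quasi regular Dirichlet forms and the stochastic quantization problem}, in: Festschrift Masatoshi Fukushima, World Scientific, 2015; arXiv:1404.2757.
\bibitem{AR} S.~Albeverio and M.~R\"ockner, \emph{Stochastic differential equations in infinite dimensions: solutions via Dirichlet forms}, Probab. Theory Related Fields 89 (1991), 347--386.
\bibitem{BBS} G.~Bouchitt\'e, G.~Buttazzo and P.~Seppecher, \emph{Energies with respect to a measure and applications to low dimensional structures}, Calc. Var. Partial Differential Equations 5 (1997), 37--54.
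\bibitem{DPD03} G.~Da Prato and A.~Debussche, \emph{Strong solutions to the stochastic quantization equations}, Ann. Probab. 31 (2003), 1900--1916.
\bibitem{DPD20} G.~Da Prato and A.~Debussche, \emph{Gradient estimates and maximal dissipativity for the Kolmogorov operator in \(\Phi^4_2\)}, Electron. Commun. Probab. 25 (2020).
\bibitem{DiM} S.~Di Marino, \emph{Sobolev and BV spaces on metric measure spaces via derivations and integration by parts}, arXiv:1409.5620.
\bibitem{Ebe} A.~Eberle, \emph{Uniqueness and non-uniqueness of semigroups generated by singular diffusion operators}, Lecture Notes in Math. 1718, Springer, 1999.
\bibitem{Eld} R.~Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. 23 (2013), 532--569.
\bibitem{FS} J.~Fr\"ohlich and B.~Simon, \emph{Pure states for general \(P(\phi)_2\) theories: construction, regularity and variational equality}, Ann. of Math. 105 (1977), 493--526.
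\bibitem{FKK} M.~Fujisaki, G.~Kallianpur and H.~Kunita, \emph{Stochastic differential equations for the non linear filtering problem}, Osaka J. Math. 9 (1972), 19--40.
\bibitem{GRS} F.~Guerra, L.~Rosen and B.~Simon, \emph{The \(P(\phi)_2\) Euclidean quantum field theory as classical statistical mechanics}, Ann. of Math. 101 (1975), 111--259.
\bibitem{HS} R.~Holley and D.~Stroock, \emph{In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state}, Comm. Math. Phys. 55 (1977), 37--45.
\bibitem{KR} H.~Kawabi and M.~R\"ockner, \emph{Essential self-adjointness of Dirichlet operators on a path space with Gibbs measures via an SPDE approach}, J. Funct. Anal. 242 (2007), 486--518.
\bibitem{LR} V.~Liskevich and M.~R\"ockner, \emph{Strong uniqueness for certain infinite dimensional Dirichlet operators and applications to stochastic quantization}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 27 (1998), 69--91.
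\bibitem{LP} D.~Lu\v{c}i\'c and E.~Pasqualetto, \emph{Yet another proof of the density in energy of Lipschitz functions}, Manuscripta Math. 175 (2024).
\bibitem{MW} J.-C.~Mourrat and H.~Weber, \emph{Global well-posedness of the dynamic \(\Phi^4\) model in the plane}, Ann. Probab. 45 (2017), 2398--2476.
\bibitem{Nag} H.~Nagoji, \emph{Maximal dissipativity for the Dirichlet operator associated to the dynamical \(\Phi^4\) model on the plane}, arXiv:2611.19677.
\bibitem{PS} E.~Pasqualetto and G.~E.~Sodini, \emph{Functions of bounded variation and Lipschitz algebras in metric measure spaces}, arXiv preprint, 2025.
\bibitem{RZ} M.~R\"ockner and T.-S.~Zhang, \emph{Uniqueness of generalized Schr\"odinger operators and applications}, J. Funct. Anal. 105 (1992), 187--231.
\bibitem{RZZ} M.~R\"ockner, R.~Zhu and X.~Zhu, \emph{Restricted Markov uniqueness for the stochastic quantization of \(P(\Phi)_2\) and its applications}, J. Funct. Anal. 272 (2017), 4263--4303.
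\bibitem{Sim} B.~Simon, \emph{The \(P(\phi)_2\) Euclidean (quantum) field theory}, Princeton University Press, 1974.
\bibitem{ZZ} R.~Zhu and X.~Zhu, \emph{Dirichlet form associated with the \(\Phi^4_3\) model}, Electron. J. Probab. 23 (2018), no.~78, 1--31.
\end{thebibliography}
\end{document}
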